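\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\cL{\mathcal{L}}
\newcommand\cP{\mathcal{P}}
\newcommand\cB{\mathcal{B}}
\newcommand\cS{\mathcal{S}}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\renewcommand{\epsilon}{\varepsilon}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}

\begin{document}

\title[Calogero--Moser turbulence via the uncertainty principle]{Turbulence in the Continuum Calogero--Moser Model via the Uncertainty Principle}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Hogan and Kowalski proved that the focusing continuum Calogero--Moser model has smooth solutions, of mass just above $2\pi$, whose $H^s$ norms diverge for every $s>0$. We give a short proof of this theorem by applying Heisenberg's inequality to a corrected eigenfunction of the Lax operator. The argument covers all Schwartz data of negative momentum in the Hardy space, and so every mass above $2\pi$. It also shows that if such a solution does not blow up in finite time, then its Sobolev norms grow faster than any power of time.
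\end{abstract}

\maketitle

\section{Introduction}

We consider the focusing \emph{continuum Calogero--Moser model}, or \emph{Calogero--Moser derivative NLS},
\begin{equation}\tag{CCM}\label{CCM}
    iu_t + u_{xx} - 2iu\,\Pi^+\partial_x(|u|^2) = 0,
\end{equation}
in which $\Pi^+$ projects onto nonnegative frequencies. At each time, the unknown lies in a Hardy--Sobolev space
\begin{equation*}
    H^s_+ := \{f\in H^s(\R) : \operatorname{supp}\widehat f\subset[0,\infty)\},\qquad s\geq0.
\end{equation*}
The equation was obtained in \cite{ABW} as a formal continuum limit of the Calogero--Moser particle system. Its defocusing counterpart had arisen earlier in the study of internal waves \cite{Pelinovsky}.

G\'erard and Lenzmann \cite{GL} showed that \eqref{CCM} admits the Lax pair
\begin{equation*}
    \cL_u = D - u\Pi^+\overline u \qtq{and} \cP_u = -iD^2 + 2iuD\Pi^+\overline u, \qtq{where} D=-i\partial_x.
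\end{equation*}
Among the resulting conserved quantities are the mass, momentum, and energy:
\begin{equation*}
    M(u)=\|u\|_{L^2}^2,\qquad P(u)=\langle u,\cL_uu\rangle,\qquad E(u)=\tfrac12\|\cL_uu\|_{L^2}^2.
\end{equation*}
The stationary soliton $Q(x)=\sqrt2/(x+i)$ has mass $2\pi$. Smooth solutions of smaller mass are global and bounded in every $H^s$, whereas the multisolitons, of mass $4\pi,6\pi,\dots$, have $H^s$ norms of size $|t|^{2s}$ at large times \cite{GL}.

Hogan and Kowalski \cite{HK} proved that $2\pi$ is the exact threshold for such growth. For each sufficiently small $\epsilon>0$, they found a smooth solution of mass $2\pi+\epsilon$ whose $H^s$ norms, $s>0$, diverge at both ends of its lifespan, at least as fast as $|t|^s$ at an infinite end. Our purpose is to give a simpler proof of their theorem. It comes out in the following stronger form, where $\cS_+$ is the set of Schwartz functions in $H^0_+$.

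\begin{theorem}[Turbulent behaviour]\label{main}
For every $\epsilon>0$, there is $u_0\in\cS_+$ with $M(u_0)=2\pi+\epsilon$ and $P(u_0)<0$.

For any $u_0\in\cS_+$ with $P(u_0)<0$, the maximal lifespan solution $u$ of \eqref{CCM} belongs to $C((T_-,T_+);H^s_+)$ and satisfies
\begin{equation*}
    \lim_{t\to T_\pm}\|u(t)\|_{H^s}=\infty\qquad\text{for all } s>0.
\end{equation*}
If $T_\pm=\pm\infty$, then for all $s>0$ and $N>0$,
\begin{equation}\label{rate}
    \|u(t)\|_{H^s}\gtrsim |t|^N \qtq{for} \pm t\geq0.
\end{equation}
\end{theorem}

The choice $N=s$ recovers \cite[Theorem~1.1]{HK}. Like that result, Theorem~\ref{main} does not decide whether $T_\pm$ are finite.

The proof in \cite{HK} has two halves. One is an orbital stability theorem for $Q$, which rests on the compactness of minimizing sequences established in \cite{GL}. The other is a dispersive estimate, which rests on the explicit formula and resolvent bounds of Killip, Laurens, and Vi\c{s}an \cite{KLV}. The equicontinuity theory of \cite{KLV} is used to treat finite lifespans. None of these ingredients is needed here, and the solution is never compared with a soliton.

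More is now known about blowup for this model. Kim, Kim, and Kwon \cite{KKK} used modulation analysis to construct finite-time blowup from data in $\cS_+$ of mass arbitrarily close to $2\pi$. Soliton resolution is proved in \cite{KK}, and single-bubble blowup rates are classified in \cite{JKKK}. On the torus, Chen and Lenzmann \cite{CL} derived finite-time blowup from the explicit formula, by finding a unimodular eigenvalue of the contraction that appears there. They also announce rational examples on the line, obtained by the same strategy; we have not seen that work.

The only facts about \eqref{CCM} that we assume are the local theory and the Lax equation, both from \cite[\S2]{GL}; see Proposition~2.1, Theorem~2.1, and Lemma~2.3 there, with the remark following that lemma.

\begin{proposition}[\cite{GL}]\label{local}
Each $u_0\in H^\infty_+$ launches a unique maximal lifespan solution $u$, which lies in $C((T_-,T_+);H^s_+)$ for all $s\geq0$ and conserves $M$ and $E$. If $T_\pm$ is finite, then $\|u(t)\|_{H^1}\to\infty$ as $t\to T_\pm$. Moreover,
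\begin{equation}\label{lax}
    \tfrac{d}{dt}\cL_u=[\cB_u,\cL_u],\qtq{where}
    \cB_u:=\cP_u+i\cL_u^2=u\Pi^+\overline{u_x}-u_x\Pi^+\overline u+i(u\Pi^+\overline u)^2.
\end{equation}
\end{proposition}

The blowup criterion is the usual consequence of local well-posedness in $H^1_+$ and persistence of regularity.

\subsection{Overview of proof}
The unitary flow generated by $\cP_{u(t)}$ conjugates $\cL_{u(t)}$ to $\cL_{u_0}$, and it conjugates $x$ to $x+2t\cL_{u_0}$. Also, $D$ differs from $\cL_{u(t)}$ by an operator of norm $O(\|u(t)\|_{H^1})$. Heisenberg's inequality therefore turns any approximate eigenfunction of $x+2t\cL_{u_0}$ into a lower bound for $\|u(t)\|_{H^1}$. This is Theorem~\ref{uncertainty}.

If $P(u_0)<0$, then $\cL_{u_0}$ has a simple eigenvalue $\lambda<0$, with normalized eigenfunction $\psi\in\cS_+$. Taking $\mu=\langle\psi,x\psi\rangle$, we can solve $(\cL_{u_0}-\lambda)\chi=(x-\mu)\psi$ in $\cS_+$. Then
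\begin{equation*}
    \bigl(x+2t\cL_{u_0}-2t\lambda-\mu\bigr)\bigl(\psi-\tfrac1{2t}\chi\bigr)=-\tfrac1{2t}(x-\mu)\chi,
\end{equation*}
and so $\|u(t)\|_{H^1}\gtrsim|t|$. This is the rate of \cite{HK}. Repeating the correction gives any power of $|t|$; see Theorem~\ref{quasimodes}.

Finally, conservation of energy yields $\|u(t)\|_{H^s}\gtrsim\|u(t)\|_{H^1}^s$ for all $s>0$; see Lemma~\ref{norms}. This carries both the growth bound and the blowup criterion from $H^1$ to $H^s$.

\subsection{Acknowledgements}
Several ideas below are borrowed. The use of Schwartz perturbations of a multiple of $Q$, chosen so that the Lax operator has a negative eigenvalue, is due to \cite{HK}. Lemma~\ref{propagator} is a local-in-time form of \cite[Proposition~2.3]{KLV}. The identity in Lemma~\ref{position} underlies the explicit formula of \cite{KLV}, which follows G\'erard \cite{Gerard}; it is used in \cite{KLMV} to prove small-mass scattering. The spectral facts in Lemma~\ref{eigenvalue} are from \cite[Proposition~5.1]{GL} and \cite[Proposition~2.2]{KLV}. We reprove all of these for completeness. The expansion in Theorem~\ref{quasimodes} is the Rayleigh--Schr\"odinger series, familiar from spectral concentration in the Stark effect \cite[\S XII.5]{RS}. Our contribution is to combine these tools with the uncertainty principle.

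\subsection{Notation}
We write $A\lesssim B$ when $A\leq CB$. The constant $C$ may depend on $u_0$ and on the exponents $s,n,N$, but never on time. We set $\langle f,g\rangle=\int\overline fg$, $L^2_+=H^0_+$, and $H^\infty_+=\bigcap_sH^s_+$. Within an operator, a function stands for multiplication by that function.

For $u\in H^\infty_+$, the operator $u\Pi^+\overline u$ is bounded on each $H^k_+$. On $L^2_+$ it is self-adjoint, with norm at most $\|u\|_{L^\infty}^2$. Hence $\cL_u$ is self-adjoint on $L^2_+$, and the domain of $\cL_u^k$ is $H^k_+$, with equivalent norms.

A function lies in $\cS_+$ exactly when its Fourier transform is a Schwartz function supported in $[0,\infty)$. Thus $\cS_+$ is preserved by $x$, by $D$, and by $(D-\lambda)^{-1}$ for $\lambda<0$.

\section{An uncertainty principle}

Throughout this section, $u$ is the solution with nonzero initial data $u_0\in H^\infty_+$. Our aim is the following estimate.

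\begin{theorem}[Uncertainty principle]\label{uncertainty}
Uniformly for $f\in\cS_+$, $a\in\C$, and $t\in(T_-,T_+)$,
\begin{equation*}
    \|f\|_{L^2}^2\lesssim\|u(t)\|_{H^1}\,\|f\|_{H^1}\,\|(x+2t\cL_{u_0}-a)f\|_{L^2}.
\end{equation*}
\end{theorem}

We first recall the flow generated by $\cP_{u(t)}$ and its action on $x$.

\begin{lemma}[Lax propagator]\label{propagator}
There are unitary operators $U(t)$ on $L^2_+$, with $U(0)=I$, such that for $f\in H^\infty_+$ the map $t\mapsto U(t)f$ is $C^1$ into each $H^k_+$ and
\begin{equation}\label{U}
    \partial_tU(t)f=\cP_{u(t)}U(t)f,\qquad \cL_{u(t)}U(t)f=U(t)\cL_{u_0}f.
\end{equation}
\end{lemma}

\begin{proof}
The operator $\cB_{u(t)}$ is skew-adjoint on $L^2_+$. It is also bounded on each $H^k_+$, with norm-continuous dependence on $t$. So the linear ODE $V'=\cB_{u(t)}V$, $V(0)=I$, has a solution that is $C^1$ in the bounded operators on each $H^k_+$ and unitary on $L^2_+$. By \eqref{lax}, the function $\cL_{u(t)}V(t)f-V(t)\cL_{u_0}f$ solves the same ODE with zero data, and so it vanishes. As $\cP_u=\cB_u-i\cL_u^2$, we may take $U(t)=V(t)\exp(-it\cL_{u_0}^2)$.
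\end{proof}

\begin{lemma}[Evolution of position]\label{position}
If $f\in\cS_+$, then $xU(t)f=U(t)(x+2t\cL_{u_0})f$.
\end{lemma}

\begin{proof}
Formally, this is the identity $[x,\cP_u]=2\cL_u$. To justify it, we replace $x$ by the bounded function $\varphi_h(x)=(e^{ihx}-1)/(ih)$ with $0<h\leq1$, which preserves $H^\infty_+$. Duhamel's formula gives
\begin{equation}\label{duhamel}
    \varphi_hU(t)f=U(t)\Bigl(\varphi_hf+\int_0^tU(\tau)^*[\varphi_h,\cP_{u(\tau)}]U(\tau)f\,d\tau\Bigr).
\end{equation}
Every Fourier multiplier obeys $m(D)e^{ihx}=e^{ihx}m(D+h)$. Writing $\xi_+=\max(\xi,0)$ for the symbol of $D\Pi^+$, we obtain
\begin{equation*}
    [\varphi_h,\cP_u]=e^{ihx}\bigl(2D+h-2u\,m_h(D)\,\overline u\bigr),\qtq{where} m_h(\xi)=\frac{(\xi+h)_+-\xi_+}{h}.
\end{equation*}
Now $0\leq m_h\leq1$ and $m_h\to\mathbf 1_{[0,\infty)}$ pointwise as $h\to0$. Hence these commutators are bounded from $H^1_+$ to $L^2_+$, uniformly in $h$ and locally uniformly in time, and they converge strongly to $2\cL_u$. By \eqref{U} and dominated convergence, the right side of \eqref{duhamel} tends to $U(t)(xf+2t\cL_{u_0}f)$ in $L^2$. The left side tends to $xU(t)f$ pointwise.
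\end{proof}

\begin{proof}[Proof of Theorem~\ref{uncertainty}]
Let $g=U(t)f$, so that $g\in H^\infty_+$ and $xg\in L^2$. Integration by parts gives Heisenberg's inequality:
\begin{equation*}
    \|f\|_{L^2}^2=\|g\|_{L^2}^2=-2\Re\int(x-\Re a)\,\overline g\,g_x\,dx\leq2\|(x-a)g\|_{L^2}\|Dg\|_{L^2}.
\end{equation*}
By Lemma~\ref{position}, $\|(x-a)g\|_{L^2}=\|(x+2t\cL_{u_0}-a)f\|_{L^2}$. For the other factor, we write $D=\cL_{u(t)}+u(t)\Pi^+\overline{u(t)}$ and use \eqref{U}:
\begin{equation*}
    \|Dg\|_{L^2}\leq\|\cL_{u_0}f\|_{L^2}+\|u(t)\|_{L^\infty}^2\|f\|_{L^2}\lesssim\|u(t)\|_{H^1}\|f\|_{H^1}.
\end{equation*}
The last step uses $\|u\|_{L^\infty}^2\leq\|u\|_{L^2}\|u\|_{H^1}$ and the fact that $\|u(t)\|_{L^2}$ is a positive constant.
\end{proof}

\section{Approximate eigenfunctions}

We now construct test functions for Theorem~\ref{uncertainty}. In this section, $u_0\in\cS_+$ satisfies $P(u_0)<0$, and $\cL=\cL_{u_0}$.

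\begin{theorem}[Approximate eigenfunctions]\label{quasimodes}
For each $n\geq1$, there are polynomials $f(b)=\sum_{k=0}^nb^k\psi_k$ and $\mu(b)=\sum_{k=0}^nb^k\mu_k$, with $\psi_k\in\cS_+$, $\mu_k\in\C$, and $\|\psi_0\|_{L^2}=1$, such that
\begin{equation*}
    \|(\cL+bx-\mu(b))f(b)\|_{L^2}\lesssim|b|^{n+1}\qtq{for}-1\leq b\leq1.
\end{equation*}
\end{theorem}

The proof requires only that we can invert $\cL-\lambda$ within $\cS_+$, up to one orthogonality condition.

\begin{lemma}[Negative eigenvalue]\label{eigenvalue}
The operator $\cL$ has an eigenvalue $\lambda<0$ with a normalized eigenfunction $\psi_0\in\cS_+$. For every $g\in\cS_+$ orthogonal to $\psi_0$, the equation $(\cL-\lambda)\psi=g$ has a solution $\psi\in\cS_+$.
\end{lemma}

\begin{proof}
The operator $\overline{u_0}(|D|+1)^{-1}$ is Hilbert--Schmidt, so $\cL$ is a relatively compact perturbation of $D$ on $L^2_+$. By Weyl's theorem, its essential spectrum is $[0,\infty)$. Since $\langle u_0,\cL u_0\rangle<0$, it has an isolated eigenvalue $\lambda<0$, and the range of $\cL-\lambda$ is $\ker(\cL-\lambda)^\perp$.

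Suppose that $\psi\in H^1_+$ solves $(\cL-\lambda)\psi=g$ with $g\in\cS_+$. Then
\begin{equation*}
    \psi=(D-\lambda)^{-1}\bigl[g+u_0\Pi^+(\overline{u_0}\psi)\bigr],
\end{equation*}
and iterating shows that $\psi\in H^\infty_+$. All derivatives of $\Pi^+(\overline{u_0}\psi)$ are then bounded, so the bracket lies in $\cS_+$. Therefore $\psi\in\cS_+$. This applies in particular to eigenfunctions.

It remains to check that $\lambda$ is simple. For Schwartz $v$ we have $[x,\Pi^+]v=\frac{i}{2\pi}\int v$. Thus every $\psi\in\ker(\cL-\lambda)$ satisfies
\begin{equation}\label{2pi}
    0=\langle\psi,[x,\cL]\psi\rangle=i\|\psi\|_{L^2}^2-\tfrac{i}{2\pi}|\langle u_0,\psi\rangle|^2.
\end{equation}
So the functional $\langle u_0,\cdot\,\rangle$ is injective on the eigenspace, which must be one-dimensional.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{quasimodes}]
Take $\mu_0=\lambda$ and $\psi_0$ from Lemma~\ref{eigenvalue}. For $1\leq k\leq n$, the coefficient of $b^k$ in $(\cL+bx-\mu(b))f(b)$ vanishes if
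\begin{equation*}
    (\cL-\lambda)\psi_k=\mu_k\psi_0-x\psi_{k-1}+\sum_{j=1}^{k-1}\mu_j\psi_{k-j}.
\end{equation*}
Given the earlier coefficients, choose $\mu_k$ to make the right side orthogonal to $\psi_0$. Lemma~\ref{eigenvalue} then supplies $\psi_k\in\cS_+$. With these choices, $(\cL+bx-\mu(b))f(b)$ is $b^{n+1}$ times a polynomial in $b$ with coefficients in $\cS_+$.
\end{proof}

\section{Growth of Sobolev norms}

To prove Theorem~\ref{main}, we still need to exhibit the initial data and to pass from $H^1$ to $H^s$.

\begin{lemma}[Initial data]\label{data}
For every $\epsilon>0$, there is $u_0\in\cS_+$ with $M(u_0)=2\pi+\epsilon$ and $P(u_0)<0$.
\end{lemma}

\begin{proof}
Partial fractions give $\Pi^+(|Q|^2)=i/(x+i)$, and so $Q\,\Pi^+(|Q|^2)=DQ$. It follows that $\langle Q,DQ\rangle=\|\Pi^+(|Q|^2)\|_{L^2}^2=\pi$. Choosing $c>1$ with $2\pi c^2=2\pi+\epsilon$, we get
\begin{equation*}
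    M(cQ)=2\pi+\epsilon\qtq{and}P(cQ)=\pi(c^2-c^4)<0.
\end{equation*}
Approximate $cQ$ in $H^1$ by functions with Fourier transforms in $C_c^\infty((0,\infty))$, and multiply these by constants tending to $1$ to restore the mass. As $P$ is continuous on $H^1_+$, any sufficiently close approximant will do.
\end{proof}

\begin{lemma}[Comparison of norms]\label{norms}
Let $u$ be a nonzero $H^\infty_+$ solution of \eqref{CCM} and let $s>0$. Then $\|u(t)\|_{H^s}\gtrsim\|u(t)\|_{H^1}^s$ for all $t\in(T_-,T_+)$.
\end{lemma}

\begin{proof}
Set $\Lambda=\|u(t)\|_{H^{1/3}}^3$, and note that $\Lambda\gtrsim1$ by conservation of mass. We have $Du=\cL_uu+u\Pi^+(|u|^2)$. Conservation of mass and energy, the boundedness of $\Pi^+$ on $L^3$, and the embedding $H^{1/3}\subset L^6$ therefore give
\begin{equation}\label{H1}
    \|u(t)\|_{H^1}\lesssim1+\|u(t)\|_{L^6}^3\lesssim\Lambda.
\end{equation}
So it suffices to show that $\Lambda^s\lesssim\|u(t)\|_{H^s}$.

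For $s\geq\frac13$, this follows from the interpolation inequality $\Lambda\leq\|u\|_{L^2}^{3-1/s}\|u\|_{H^s}^{1/s}$. For $s<\frac13$, write $\frac13=\theta s+(1-\theta)$ with $0<\theta<1$. Interpolation and \eqref{H1} yield
\begin{equation*}
    \Lambda^{\theta s+(1-\theta)}=\|u\|_{H^{1/3}}\leq\|u\|_{H^s}^\theta\|u\|_{H^1}^{1-\theta}\lesssim\|u\|_{H^s}^\theta\,\Lambda^{1-\theta},
\end{equation*}
and we cancel $\Lambda^{1-\theta}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The first assertion is Lemma~\ref{data}. Now let $u_0\in\cS_+$ have $P(u_0)<0$, and fix $s>0$. Proposition~\ref{local} provides the solution and its regularity. If $T_\pm$ is finite, then $\|u(t)\|_{H^1}\to\infty$ as $t\to T_\pm$, and Lemma~\ref{norms} gives the same conclusion in $H^s$.

Suppose instead that $T_\pm=\pm\infty$. Given $N>0$, choose an integer $n\geq N/s$ and take $f(b)$ and $\mu(b)$ from Theorem~\ref{quasimodes}, with $b=1/(2t)$. For large $|t|$ we have $\|f(b)\|_{L^2}\geq\frac12$, $\|f(b)\|_{H^1}\lesssim1$, and
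\begin{equation*}
    \bigl\|\bigl(x+2t\cL_{u_0}-2t\mu(b)\bigr)f(b)\bigr\|_{L^2}=|b|^{-1}\bigl\|\bigl(\cL_{u_0}+bx-\mu(b)\bigr)f(b)\bigr\|_{L^2}\lesssim|t|^{-n}.
\end{equation*}
Theorem~\ref{uncertainty} now shows that $\|u(t)\|_{H^1}\gtrsim|t|^n$ when $\pm t$ is large. By Lemma~\ref{norms},
\begin{equation*}
    \|u(t)\|_{H^s}\gtrsim|t|^{ns}\geq|t|^N
\end{equation*}
for such $t$. On the remaining bounded interval, \eqref{rate} follows from $\|u(t)\|_{H^s}\geq\|u_0\|_{L^2}$.
\end{proof}

Negativity of the momentum served only to produce a negative eigenvalue. The conclusions of Theorem~\ref{main} thus hold for every $u_0\in\cS_+$ whose Lax operator has one. The threshold itself can be read from \eqref{2pi}: by the Cauchy--Schwarz inequality, such an eigenvalue requires $M(u_0)\geq2\pi$.

\end{document}
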